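\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}

\allowdisplaybreaks[4]

\title[Concentration implies freeness]{Concentration implies freeness for
independent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

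\begin{document}

\begin{abstract}
We prove that independent random matrices which satisfy a concentration
inequality are asymptotically free. Neither invariance nor independence of
the entries is required. Freeness always holds with amalgamation over the
deterministic matrices, and it holds in the ordinary sense under a natural
condition on each ensemble separately. The convex concentration property
gives convergence of traces of noncommutative polynomials. A Poincar\'e
inequality gives convergence of their operator norms, that is, strong
asymptotic freeness.
\end{abstract}

\maketitle


\section{Introduction}

This paper has its origin in a proviso in the work of Meckes and Szarek
\cite{MS}. They showed that the trace of a noncommutative polynomial in
random matrices is concentrated for every ensemble with the convex
concentration property. It follows that the normalized trace converges
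almost surely, provided that its expectation converges. The limit itself is
left to a separate computation, which in the known cases draws on
invariance, on Gaussian structure or on independence of the entries. The
much finer fact that operator norms of polynomials converge has likewise
been established model by model. Our aim is to show that concentration alone
determines how independent ensembles interact: it forces them to be
asymptotically free, and strongly so.

We first recall the convex concentration property and the Poincar\'e
inequality. We then state the main theorem, which reduces the (strong)
asymptotic freeness of independent concentrated ensembles to conditions on
one ensemble at a time. A companion theorem describes what happens when no
such conditions are imposed. Among the consequences are a proof of the strong
convergence of Haar unitary matrices which uses only a spectral gap and the
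identities $\E U^k=0$, and strong asymptotic freeness for log-concave
ensembles with very little symmetry.

The method is inspired by Voiculescu's derivation of subordination from the
free difference quotient \cite{Voi00}. We apply his idea at finite size, with
ordinary derivatives, and let the Poincar\'e inequality play the role which
invariance has in earlier work. The resulting error is of exactly the same
order as the contribution of one outlying eigenvalue, so a further argument
is needed to rule such eigenvalues out.


\section{Two concentration properties}

Let $X$ be a random vector in a Euclidean space. Following \cite{MS}, we say
that $X$ has the \emph{convex concentration property} (CCP) if every convex
$1$-Lipschitz function of $X$ deviates from its median by $t$ or more with
probability at most $K_0e^{-\kappa_0t^2}$. The constants $K_0,\kappa_0>0$ will
always be independent of the dimension. By Talagrand's inequality, vectors
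with independent uniformly bounded coordinates have the CCP.

We say that $X$ satisfies the \emph{Poincar\'e inequality} $\mathrm{PI}(v)$ if
$\Var f(X)\le v^2\,\E\abs{\nabla f(X)}^2$ for all $C^1$ functions $f$ with
bounded gradient. Summing over coordinates, we get for vector-valued $F$
\begin{equation}\label{E:PI}
\E\abs{F(X)-\E F(X)}^2\le v^2\,\E\sum_B\abs{dF(X)[B]}^2,
\end{equation}
where $B$ runs over an orthonormal basis. If $X$ is bounded, $F$ may be any
$C^1$ function. We will use three standard facts (see \cite{Ledoux}). A
concatenation of independent vectors satisfying $\mathrm{PI}(v)$ satisfies
$\mathrm{PI}(v)$. The image of $X$ under an $L$-Lipschitz map satisfies
$\mathrm{PI}(Lv)$, as one sees by mollifying the map. Finally, for
$1$-Lipschitz $f$,
\begin{equation}\label{E:GM}
\Prob\bigl[\abs{f(X)-\E f(X)}\ge t\bigr]\le Ce^{-ct/v}.
\end{equation}

We write $M_n$ for the complex $n\times n$ matrices, $\tr$ for the
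unnormalized trace, $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_2$
for the Hilbert--Schmidt norm. Concentration of matrices and of tuples of
matrices always refers to the latter. Recall that if $\phi$ is an
$L$-Lipschitz function on $\R$, then $A\mapsto\phi(A)$ is $L$-Lipschitz for
$\norm{\cdot}_2$ on Hermitian matrices.

For matrices normalized to have operator norm of order one, the natural scale
is $v^2=C/n$. This is the scale of the Gaussian ensembles, of Haar measure on
$U(n)$ and $SO(n)$ \cite{EMeckes}, and of any density $e^{-nV}$ with
$D^2V\ge cI$. By a theorem of Klartag \cite{Klartag}, an arbitrary log-concave
random matrix whose covariance operator has norm at most $C/n$ satisfies
$\mathrm{PI}(v)$ with $v^2=C'(\log n)/n$. Lipschitz images of these examples
form a very large class, in which the dependence between the entries admits
no simple description.


\section{Independent ensembles: the main results}

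Fix $m$ and $r$. For each $n$, let $\X_1,\dotsc,\X_m$ be \emph{independent}
random $r$-tuples $\X_j=(X_{j1},\dotsc,X_{jr})$ of Hermitian $n\times n$
matrices, and let $\X=(\X_1,\dotsc,\X_m)$. The dependence on $n$ is
suppressed, and limits are taken as $n\to\infty$. Non-Hermitian matrices are
included by passing to real and imaginary parts. Polynomials are
noncommutative and do not depend on $n$. We consider two hypotheses, in which
$K$ is a constant.
\begin{itemize}
\item[(C)] Each $\sqrt n\,\X_j$ has the CCP, and $\norm{\E X_{ja}}\le K$.
\item[(P)] Each $\X_j$ satisfies $\mathrm{PI}(v_n)$, and $\norm{X_{ja}}\le K$
  almost surely.
\end{itemize}
Below, $c_0>0$ is a small absolute constant.

\begin{thm}\label{T:main}
Let $\s_1,\dotsc,\s_m$ be free $r$-tuples of self-adjoint elements in a
$C^*$-algebra with a faithful tracial state $\tau$. For a polynomial $Q$ in
$r$ variables, put
\[
\Delta_j(Q)=\E Q(\X_j)-\tau\bigl(Q(\s_j)\bigr)I.
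\]
\begin{enumerate}
\item[(a)] Assume either {\rm (C)}, or {\rm (P)} with $v_n\to0$. If
  $n^{-1/2}\norm{\Delta_j(Q)}_2\to0$ for all $j$ and $Q$, then for every
  polynomial $P$, almost surely,
  \[
  n^{-1}\tr P(\X_1,\dotsc,\X_m)\to\tau\bigl(P(\s_1,\dotsc,\s_m)\bigr).
  \]
\item[(b)] Assume {\rm (P)} with $v_n^2=o(n^{-1+c_0})$. If
  $\norm{\Delta_j(Q)}\to0$ and $\limsup\E\norm{Q(\X_j)}\le\norm{Q(\s_j)}$ for
  all $j$ and $Q$, then for every polynomial $P$, almost surely,
  \[
  \norm{P(\X_1,\dotsc,\X_m)}\to\norm{P(\s_1,\dotsc,\s_m)}.
  \]
\end{enumerate}
\end{thm}

Without the condition on $\Delta_j$, the ensembles may share a deterministic
structure, such as a variance profile. The next theorem says that this is the
only obstruction to freeness.

Suppose that $\X_j$ is defined on a probability space $\Xi_j$, and let
$\mathcal A_j=L^\infty(\Xi_j;M_n)$. This algebra has the trace $n^{-1}\E\tr$
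and the conditional expectation $\E$ onto the constant matrices. Let
$(\mathcal M_n,\tau_n)$ be the free product of the $\mathcal A_j$ with
amalgamation over $M_n$ (see \cite{VDN}). It is a von Neumann algebra with a
faithful normal trace, generated by copies of the $\mathcal A_j$. Its
trace-preserving conditional expectation $E$ onto $M_n$ agrees with $\E$ on
each $\mathcal A_j$, and
\[
E(a_1\dotsm a_k)=0\quad\text{whenever}\quad
a_i\in\mathcal A_{j_i},\quad Ea_i=0,\quad j_i\ne j_{i+1}.
\]
The \emph{free model} of $\X$ is $\x=(\x_1,\dotsc,\x_m)$, where $\x_j$ is the
copy of $\X_j$ in $\mathcal M_n$. Under (C) its entries may be unbounded, but
they lie in $\bigcap_{q<\infty}L^q(\mathcal M_n)$.

\begin{thm}\label{T:model}
Let $P$ be a polynomial.
\begin{enumerate}
\item[(a)] The difference $n^{-1}\E\tr P(\X)-\tau_n(P(\x))$ is $O(1/n)$ under
  {\rm (C)}, and it tends to $0$ under {\rm (P)} with $v_n\to0$.
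\item[(b)] Under {\rm (P)} with $v_n^2=o(n^{-1+c_0})$, almost surely,
  \[
  \limsup\bigl(\norm{P(\X)}-\norm{P(\x)}\bigr)\le0 .
  \]
\end{enumerate}
\end{thm}

\noindent{\bf Remarks:}
\begin{enumerate}
\item If the law of $\X_j$ is invariant under conjugation by \emph{any}
  irreducible group of unitaries, then $\E Q(\X_j)$ is scalar by Schur's
  lemma. The condition on $\Delta_j$ then says only that the expected
  normalized traces converge. Signed permutations suffice, and so does the
  group generated by the clock and shift matrices.

\item For independent copies of one ensemble, the conditions of
  Theorem~\ref{T:main} are necessary as well as sufficient. Indeed, let
  $A_j=Q(\X_j)-\tau(Q(\s_j))I$. Then
  $\norm{\Delta_1(Q)}_2^2=\E\tr(A_1A_2^*)$, which is $o(n)$ if two copies are
  asymptotically free. Also $\norm{\Delta_1(Q)}\le\E\norm{m^{-1}\sum_jA_j}$,
  and the limit of the right side is $O(m^{-1/2})$ if $m$ copies are strongly
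  asymptotically free. The remaining condition in (b) is a special case of
  the conclusion.

\item Deterministic matrices of bounded norm satisfy both (C) and (P), so they
  may appear in Theorem~\ref{T:model}. The rate $1/n$ there is optimal, as
  $P=X_1X_2X_1X_2$ shows for GOE matrices.

\item The boundedness in (P) is harmless at the scale of part (b). If the
  median of $\norm{X_{ja}}$ is at most $K-1$, replace $X_{ja}$ by
  $\phi(X_{ja})$, where $\phi(x)=\max\{-K,\min\{x,K\}\}$. This preserves
  $\mathrm{PI}(v_n)$ and any invariance. By \eqref{E:GM}, almost surely it
  changes only finitely many of the matrices.

\item Discrete entries can be smoothed. Let $X$ be a Wigner matrix with
  bounded symmetric entries, and add $\eps$ times an independent Gaussian
  Wigner matrix. By \cite{Zimmermann} the sum satisfies
  $\mathrm{PI}(C_\eps/\sqrt n)$. It is again a Wigner matrix, so
  Theorem~\ref{T:main}(b) applies to it, and one may then let $\eps\to0$.

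\item The condition $v_n\to0$ cannot be dropped from part (a): independent
  diagonal matrices commute. Nor is it enough for part (b), as is shown by
  block diagonal matrices with independent Haar unitary blocks of very slowly
  growing size. We do not know the optimal condition on $v_n$ in part (b). We
  also do not know whether the CCP can replace the Poincar\'e inequality
  there.
\end{enumerate}


\section{Consequences and earlier work}

Random matrices are said to \emph{converge strongly} if both the normalized
traces and the operator norms of all $*$-polynomials in them converge. For
a self-adjoint polynomial this implies that the spectrum converges in the
Hausdorff distance. Here are three cases in which the conditions of
Theorem~\ref{T:main} take a simple form.

\begin{cor}\label{T:cor}
Let $Y_1,\dotsc,Y_m$ be independent random $n\times n$ matrices, each of one
of the following kinds.
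\begin{enumerate}
\item[(i)] $Y_j$ is unitary, satisfies $\mathrm{PI}(v_n)$ with
  $v_n^2=o(n^{-1+c_0})$, and $\Vert\E Y_j^k\Vert\to0$ for every $k\ge1$.
\item[(ii)] $Y_j$ is an orthogonal projection, satisfies the same Poincar\'e
  inequality, and $\norm{\E Y_j-\alpha_jI}\to0$ for some $\alpha_j\in(0,1)$.
\item[(iii)] $Y_j$ is Hermitian with a log-concave law, its covariance operator
  has norm $O(1/n)$, and its law is invariant under conjugation by some
  irreducible group. Its empirical spectral measure converges in probability
  to a compactly supported measure $\mu_j$, and every neighborhood of the
  support of $\mu_j$ contains its spectrum with probability tending to one.
\end{enumerate}
Then, almost surely, $(Y_1,\dotsc,Y_m)$ converges strongly to a free family
whose $j$th member is, respectively, a Haar unitary, a projection of trace
$\alpha_j$, or a self-adjoint element with law $\mu_j$.
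\end{cor}

\begin{proof}
In case (i) a $*$-polynomial in $Y_j$ is a trigonometric polynomial, and its
norm is at most its supremum over the circle. In case (ii) it is an affine
function of $Y_j$, and its norm is at most its maximum over $\{0,1\}$. In case
(iii) use Klartag's theorem together with Remarks 1 and 4. In each case the
hypotheses of Theorem~\ref{T:main}(b), and hence those of (a), follow.
\end{proof}

For example, in case (ii) with $\alpha_1+\alpha_2\le1$, the cosine of the
smallest angle between the two random subspaces tends to
$\sqrt{\alpha_1(1-\alpha_2)}+\sqrt{\alpha_2(1-\alpha_1)}$, exactly as for
uniformly distributed subspaces. Apart from concentration, only the first
moments of the projections need to be known.

Asymptotic freeness was discovered by Voiculescu \cite{Voi91} for Gaussian
and Haar unitary matrices, and was extended to Wigner matrices by Dykema
\cite{Dykema}. Anderson and Farrell \cite{AF} showed that much less than full
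unitary invariance is needed. Freeness with amalgamation over the diagonal
appears for Gaussian band matrices in \cite{Shl} and for permutation invariant
matrices in \cite{ACDGM}. Theorem~\ref{T:main}(a) extends the almost sure
convergence in \cite[Corollary 3]{MS} from Wigner matrices to the setting of
general CCP ensembles.

Strong convergence was first proved by Haagerup and Thorbj{\o}rnsen \cite{HT}
for the GUE. It was then obtained for the other Gaussian ensembles
\cite{Schultz}, for Wigner matrices \cite{CDM,Anderson}, for convex matrix
models \cite{GS}, and for GUE and Haar matrices together with deterministic
ones \cite{Male,CM}. The case of Haar unitaries is the simplest instance of
Corollary~\ref{T:cor}(i). The Poincar\'e inequality is used in several of
these papers, but as a means of bounding the error in an equation which comes
from integration by parts or from invariance. To our knowledge it has not been
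observed that it produces the equation as well. Random permutation matrices
converge strongly on the complement of the constants \cite{BC,CGTV}, but they
are not concentrated in our sense and are not covered.

Closest to Theorem~\ref{T:model} is the theory of intrinsic freeness of
Bandeira, Boedihardjo and van Handel \cite{BBvH}. They compare a Gaussian
matrix with a small covariance operator to a free model, and Brailovskaya and
van Handel \cite{BvH} extend this to sums of many small independent matrices.
Their results permit much weaker concentration than
Theorem~\ref{T:model}(b), and are not contained in it. On the other hand, they
concern Gaussian or approximately Gaussian matrices, while our ensembles may
have any law that is sufficiently concentrated.


\section{The proof: sums of Hermitian matrices}

The statements under hypothesis (P) will follow from the special case of a
sum. We write $\lmax$ for the maximum of the spectrum.

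\begin{prop}\label{T:sum}
Let $X_1,\dotsc,X_m$ be independent random Hermitian $n\times n$ matrices
satisfying $\mathrm{PI}(v)$, with $\norm{X_j}\le1$. Let $H=\sum X_j$, and let
$h=\sum x_j$ be the corresponding sum in the free model.
\begin{enumerate}
\item[(i)] For $5m^2\le\lambda\le6m^2$,
  \[
  \abs{n^{-1}\E\tr(\lambda-H)^{-1}-\tau_n\bigl((\lambda-h)^{-1}\bigr)}\le C_mv^2 .
  \]
\item[(ii)] If $v^2\le n^{-1+c_0}$, then
  $\E\lmax(H)\le\lmax(h)+C_mn^{-c_0}$.
\end{enumerate}
\end{prop}

Let $G=(\lambda-H)^{-1}$. The main idea is to study
$\E[G\mid X_j]^{-1}+X_j$. In the free setting the analogous element is
deterministic; this is the subordination theorem of Biane \cite{Biane} and
Voiculescu \cite{Voi00}. For unitarily invariant matrices, approximate
subordination was derived from invariance in \cite{PV,Kargin,BBCF}. We observe
instead that the derivative of this matrix with respect to $X_j$ is a
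covariance of $G$. The Poincar\'e inequality for the other summands makes the
covariance small, and the Poincar\'e inequality for $X_j$ then makes the
matrix nearly constant.

As in \cite{HT}, we look for outliers in the expected trace of the resolvent.
The difficulty is that the error in this trace is of order one, and that,
unlike in \cite{Schultz}, we cannot compute it. We show only that it stays
essentially bounded as $\lambda$ approaches a supposed outlier. This is enough,
because concentration pins the outlier to a deterministic location, where it
would create a pole.

We begin with the facts needed about the free model. The second part of the
lemma is in the spirit of Lehner's formula \cite{Lehner}.

\begin{lemma}\label{T:free}
Let $x_1,\dotsc,x_m$ be self-adjoint elements of a von Neumann algebra with a
faithful normal trace, free with amalgamation over a subalgebra $\cB$, and let
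$h=\sum x_j$. Let $E$ and $E_j$ be the trace-preserving conditional
expectations onto $\cB$ and onto the algebra generated by $\cB$ and $x_j$.
\begin{enumerate}
\item[(i)] For $\lambda>\lmax(h)$, put $g=E(\lambda-h)^{-1}$,
  $r_j=E_j(\lambda-h)^{-1}$ and $\omega_j=r_j^{-1}+x_j$. Then
  $\omega_j\in\cB$, $Er_j=g$, and
  \begin{equation}\label{E:sub}
  \sum_j\omega_j=\lambda+(m-1)g^{-1}.
  \end{equation}
\item[(ii)] Let $\omega_j,g\in\cB$ be any elements such that $g$ and
  $\omega_j-x_j$ are positive and invertible and $E(\omega_j-x_j)^{-1}\le g$
  for all $j$. Then
  \[
  \lmax(h)\le\lmax\Bigl(\sum_j\omega_j-(m-1)g^{-1}\Bigr).
  \]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The subordination theorem \cite{Voi00}, applied to the $\cB$-free elements
$x_j$ and $h-x_j$, states that $(E_j(z-h)^{-1})^{-1}+x_j\in\cB$ for nonreal
$z$. Let $z\to\lambda$. Since $x_jr_j=\omega_jr_j-1$,
\[
1=E\bigl[(\lambda-h)(\lambda-h)^{-1}\bigr]
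=\lambda g-\sum_jE[x_jr_j]=\lambda g-\sum_j(\omega_jg-1),
\]
which is \eqref{E:sub}.

(ii) The $L^2$ space of the algebra generated by $\cB$ and the $x_j$ is the
orthogonal sum of $L^2(\cB)$ and spaces $\mathcal K_1,\dotsc,\mathcal K_m$,
where $\mathcal K_j$ is spanned by the alternating products of centered
elements whose first factor comes from the $j$th algebra. Let $\Pi_j$ be the
projection onto $\mathcal K_j^\perp$. Then $\sum\Pi_j\ge m-1$, each $\Pi_j$
commutes with left multiplication by $\cB$, and $\Pi_ja\Pi_j=E(a)\Pi_j$ for $a$
in the $j$th algebra. For $a=\omega_j-x_j$ this gives
\[
\bigl\Vert a^{-1/2}g^{-1/2}\Pi_j\bigr\Vert^2
=\bigl\Vert g^{-1/2}E(a^{-1})g^{-1/2}\Pi_j\bigr\Vert\le1 .
\]
Hence $\omega_j-x_j\ge g^{-1/2}\Pi_jg^{-1/2}$. Now sum over $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{T:sum}]
We may assume that $m\ge2$. The two parts are proved together, using
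parameters $t,\delta,\gamma$. For (i), take $t=m$ and $\delta=\gamma=1$. For
(ii), take
\[
t=\E\lmax(H),\qquad\delta=n^{-1/20},\qquad\gamma=n^{-c_0}.
\]
In this case we suppose that $n$ is large in terms of $m$ and that
$t\ge\lmax(h)+\gamma$, and we will reach a contradiction. In both cases every
$\lambda$ in the interval $J=[t+\delta,6m^2]$ exceeds $\lmax(h)$ by at least
$\gamma$. We write $a\lesssim b$ if $a\le C_m\gamma^{-C}b$, where $C$ is an
absolute constant not depending on $c_0$. This notation is used finitely many
times, so $c_0$ can be chosen small enough for all of them.

Fix a smooth function $\chi$ with $0\le\chi'\le1$, such that $\chi(x)=x$ for
$x\le t+\delta/4$ and $\chi\le t+\delta/2$ everywhere. It maps $[-m,m]$ into
itself. The differential of $H\mapsto\chi(H)$ is a contraction for
$\norm{\cdot}_2$. Outside an event of probability
\[
p=\Prob\bigl[\lmax(H)\ge t+\delta/4\bigr]
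\]
we have $\chi(H)=H$, and this differential is the identity. In case (i),
$p=0$. In case (ii), $p$ is smaller than any power of $1/n$, by \eqref{E:GM}.

For $\lambda\in J$, writing $\E_j$ for the conditional expectation given
$X_j$, define
\[
G=(\lambda-\chi(H))^{-1},\qquad\bar g=\E G,\qquad R_j=\E_jG,\qquad
\Omega_j=R_j^{-1}+X_j .
\]
Let $g,r_j,\omega_j$ be given by Lemma~\ref{T:free}(i) with $\cB=M_n$. We regard
$r_j=(\omega_j-X_j)^{-1}$ as a random matrix. The matrices $G,R_j,\bar g$ lie
between $(\lambda+m)^{-1}$ and $2/\delta$, and $r_j,g$ lie between
$(\lambda+m)^{-1}$ and $1/\gamma$. In particular, all their inverses have norm
at most $C_m$.

\medskip
\noindent\emph{Step 1: $\Omega_j$ is nearly deterministic.}
Put $\theta_j=\norm{\E_jG^4}$ and
\[
\eps^2=\max_j\E\norm{\Omega_j-\E\Omega_j}_2^2+n\delta^{-2}p .
\]
We claim that
\begin{equation}\label{E:eps}
\eps^2\lesssim nv^4\max_j\E\theta_j^{3/2}+(1+v^2)n^2\delta^{-4}p .
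\end{equation}
By independence, $\Omega_j$ is a smooth function of $X_j$. Let $G_0=G-R_j$.
Since $\E_j[GBG]=R_jBR_j+\E_j[G_0BG_0]$, the derivative of $\Omega_j$ in a
Hermitian direction $B$ is
\begin{align*}
d\Omega_j[B]&=B-R_j^{-1}\,\E_j\bigl[G\,d\chi(H)[B]\,G\bigr]R_j^{-1}\\
&=-R_j^{-1}\,\E_j[G_0BG_0]\,R_j^{-1}
+R_j^{-1}\,\E_j\bigl[G\bigl(B-d\chi(H)[B]\bigr)G\bigr]R_j^{-1}.
\end{align*}
For $\norm B_2=1$, the expected squared norm of the last term is at most
$C_m\delta^{-4}p$. To handle the first term, let $G_0'$ be a copy of $G_0$ that
is conditionally independent of it given $X_j$. When $B$ runs over an
orthonormal basis of the Hermitian matrices, $\sum_BBAB=(\tr A)I$. Therefore
\[
\sum_B\norm{\E_j[G_0BG_0]}_2^2=\E_j\bigl(\tr G_0G_0'\bigr)^2 .
\]
For a fixed Hermitian matrix $D$, the gradient of $\tr(DG)$ with respect to any
$X_i$ has norm at most $\norm{GDG}_2$. The Poincar\'e inequality for
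$(X_i)_{i\ne j}$ gives
\[
\E_j(\tr DG_0)^2\le mv^2\,\E_j\tr(G^2DG^2D)\le mv^2\,\E_j\tr(G^4D^2)
\le mv^2\theta_j\norm D_2^2 .
\]
Take $D=G_0'$ and use $\E_j\norm{G_0'}_2^2\le\E_j\tr G^2\le n\theta_j^{1/2}$.
This yields $\E_j(\tr G_0G_0')^2\le mnv^2\theta_j^{3/2}$. Now \eqref{E:eps}
follows from \eqref{E:PI} applied to $\Omega_j$ as a function of $X_j$.

\medskip
\noindent\emph{Step 2: comparison with the free model.}
Let
\[
B_j=\Omega_j-\omega_j=R_j^{-1}-r_j^{-1},\qquad b_j=\E B_j,\qquad
\beta=\max_j\norm{b_j}_2,
\]
and let $M^2=\max_j\E\norm{R_j}^2$. Thus $B_j-b_j=\Omega_j-\E\Omega_j$, and
\begin{equation}\label{E:res}
r_j-R_j=R_jB_jr_j .
\end{equation}
Take expectations in \eqref{E:res}, and multiply by $\bar g^{-1}$ on the left
and by $g^{-1}$ on the right. With the notation
\[
\bar\eta_j(b)=\bar g^{-1}\,\E\bigl[(R_j-\bar g)\,b\,(r_j-g)\bigr]g^{-1},
\]
we obtain
\begin{equation}\label{E:first}
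\bar g^{-1}-g^{-1}=b_j+\bar\eta_j(b_j)+e_j',\qquad\norm{e_j'}_2\lesssim M\eps .
\end{equation}
Next, $\E[(\lambda-H)G]$ differs from $I$ by at most
$C_m\sqrt n\,\delta^{-1}p\le C_m\eps$ in $\norm{\cdot}_2$. Moreover,
\[
\E[X_jG]=\E[X_jR_j]=(\E\Omega_j)\bar g-I+\E[(B_j-b_j)R_j].
\]
Hence $\sum_j\E\Omega_j=\lambda+(m-1)\bar g^{-1}+e_0$ with
$\norm{e_0}_2\lesssim M\eps$. Subtracting \eqref{E:sub} gives
$\sum_jb_j=(m-1)(\bar g^{-1}-g^{-1})+e_0$. Compare this with the sum of the
relations \eqref{E:first} over all indices other than $j$. The result is
\begin{equation}\label{E:linear}
b_j=\sum_{i\ne j}\bar\eta_i(b_i)+e_j,\qquad\norm{e_j}_2\lesssim M\eps .
\end{equation}

Suppose now that $\lambda\ge5m^2$. Then $R_j,r_j,\bar g,g$ all lie between
$(\lambda+m)^{-1}$ and $(\lambda-m)^{-1}$. So $M\le1$, and $\bar\eta_j$ has norm
at most $(2m/(\lambda-m))^2\le1/(4m^2)$ on the Hilbert--Schmidt class. From
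\eqref{E:linear} and \eqref{E:res} we conclude that
\begin{equation}\label{E:close}
\beta\lesssim\eps\qquad\text{and}\qquad\norm{\bar g-g}_2\lesssim\eps .
\end{equation}
In case (i), \eqref{E:eps} gives $\eps\le C_m\sqrt n\,v^2$. Since
$\abs{\tr A}\le\sqrt n\norm A_2$, this proves (i).

From now on we are in case (ii). Here $nv^4\lesssim1/n$ and $\theta_j\ge c_m$, so
\eqref{E:eps} becomes
\begin{equation}\label{E:eps2}
\eps^2\lesssim n^{-1}\max_j\E\theta_j^{3/2}.
\end{equation}
The trivial bound $\theta_j\le16\delta^{-4}$ gives
$\eps\lesssim n^{-1/2}\delta^{-3}=\delta^7$ on all of $J$.

\medskip
\noindent\emph{Step 3: stability of the free equations.}
Define completely positive maps $\eta_j$ on $M_n$ and $\cT$ on
$\bigoplus_{j=1}^mM_n$ by
\[
\eta_j(b)=g^{-1}\,\E\bigl[(r_j-g)\,b\,(r_j-g)\bigr]g^{-1},\qquad
(\cT b)_j=\sum_{i\ne j}\eta_i(b_i).
\]
We claim that $1-\cT$ is invertible on the Hilbert--Schmidt class, and that its
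inverse has norm $\lesssim1$.

Let $w_j=d\omega_j/d\lambda=r_j^{-1}E_j[(\lambda-h)^{-2}]\,r_j^{-1}$. By the
Schwarz inequality $w_j\ge I$, and $\kappa:=\max_j\norm{w_j}\lesssim1$.
Differentiating $g=\E(\omega_j-X_j)^{-1}$ gives
$d(g^{-1})/d\lambda=w_j+\eta_j(w_j)$. Differentiating \eqref{E:sub} then gives
$w=I+\cT w$, where $w=(w_1,\dotsc,w_m)$. Thus $\cT w\le(1-1/\kappa)w$. As $\cT$
is positive, the norm of $\cT^k$ with respect to the operator norm is
\[
\Vert\cT^kI\Vert\le\Vert\cT^kw\Vert\le\kappa(1-1/\kappa)^k .
\]
Write $\cT=N\eta$, where $\eta=\bigoplus\eta_j$ and $(Nb)_j=\sum_{i\ne j}b_i$, and
let $(Sb)_j=gb_jg$. The adjoint of $\eta$ for the trace pairing is
$S\eta S^{-1}$, and $N$ commutes with $S$. Hence
$(\cT^*)^k=S\eta\,\cT^{k-1}NS^{-1}$. By duality, the norm of $\cT^k$ on the trace
class is $\lesssim(1-1/\kappa)^{k-1}$. By interpolation the same bound holds on
the Hilbert--Schmidt class, and summing over $k$ proves the claim.

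\medskip
\noindent\emph{Step 4: \eqref{E:close} holds on all of $J$.}
Suppose that $\beta\le\delta$ at some $\lambda\in J$. Then
$\E\norm{B_j}_2^2\le\beta^2+\eps^2\le2\delta^2$. By \eqref{E:res},
$\norm{R_j}\lesssim1+\norm{B_j}_2/\delta$, and so $M\lesssim1$. Using
\eqref{E:res} again, along with the Cauchy--Schwarz inequality, we get
\begin{equation}\label{E:Rr}
\E\norm{R_j-r_j}_2\lesssim\beta+\eps\le2\delta .
\end{equation}
It follows that $\bar\eta_j-\eta_j$ has norm $\lesssim\delta$ on the
Hilbert--Schmidt class. By \eqref{E:linear} and Step 3,
$\beta\lesssim\delta\beta+\eps$. If $c_0$ is small and $n$ is large, this implies
$\beta\lesssim\eps\lesssim\delta^7$, and in particular $\beta\le\delta/2$.

Now $\beta$ is a continuous function of $\lambda$. It is at most $\delta/2$ at
$\lambda=6m^2$ by Step 2, and we have just seen that it takes no value in
$(\delta/2,\delta]$. Therefore $\beta\lesssim\eps$ throughout $J$, and by
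\eqref{E:Rr} also $\norm{\bar g-g}_2\lesssim\eps$.

\medskip
\noindent\emph{Step 5: a bounded error leaves no room for an outlier.}
We use the finite differences
$D_kf(\lambda)=\sum_{l=0}^k(-1)^l\binom kl f(\lambda+l\delta)$. Since
$D_k(\lambda-x)^{-1}=k!\,\delta^k\prod_{l=0}^k(\lambda+l\delta-x)^{-1}$, we have
\begin{equation}\label{E:diff}
\frac{c_k\,\delta^k}{(\lambda-x)^{k+1}}\le D_k(\lambda-x)^{-1}
\le\frac{k!\,\delta^k}{(\lambda-x)^{k+1}}
\qquad\text{for }\lambda-x\ge\delta/2 .
\end{equation}
Let $t+\delta\le\lambda\le t+21\delta$. Applying \eqref{E:diff} with $k=3$ to
$\chi(H)$ and to $h$, we find that
\[
c\,\delta^3\theta_j\le\norm{D_3R_j}\le6\delta^3\gamma^{-4}+\norm{D_3(R_j-r_j)} .
\]
By \eqref{E:res} and Step 4,
$\E\norm{R_j-r_j}^2\lesssim\delta^{-2}\eps^2\lesssim\delta^{12}$ throughout $J$.
Hence $\E\theta_j^2\lesssim1$. Now \eqref{E:eps2} improves to
$\eps\lesssim n^{-1/2}$, and Step 4 gives
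\begin{equation}\label{E:trace}
\abs{\tr\bar g-\tr g}\lesssim1\qquad\text{for }t+\delta\le\lambda\le t+21\delta .
\end{equation}

Finally, take $\lambda=t+\delta$ and $k=20$. By \eqref{E:diff},
$D_{20}\tr g\le20!\,n\delta^{20}\gamma^{-21}\lesssim1$. So
$D_{20}\tr\bar g\lesssim1$, by \eqref{E:trace}. On the other hand, by
\eqref{E:GM}, with probability at least $1/2$ we have $\lmax(H)\ge t-\delta$, and
then $\norm G\ge1/(2\delta)$. Thus
\[
D_{20}\tr\bar g\ge c\,\delta^{20}\,\E\tr G^{21}\ge c'/\delta .
\]
We conclude that $n^{1/20}\le C_mn^{Cc_0}$, which is false if $c_0$ is small and
$n$ is large. This proves (ii) for large $n$. For the remaining $n$ it holds
after increasing $C_m$.
\end{proof}

Together with Lemma~\ref{T:free}(ii), the proposition gives an inequality in
which no operator algebra appears. Under the hypotheses of part (ii), let
$\omega_j$ and $g$ be deterministic Hermitian matrices such that $\omega_j-X_j$
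is bounded below by a positive constant and $\E(\omega_j-X_j)^{-1}\le g$. Then
\begin{equation}\label{E:explicit}
\E\lmax\Bigl(\sum_jX_j\Bigr)\le\lmax\Bigl(\sum_j\omega_j-(m-1)g^{-1}\Bigr)
+C_mn^{-c_0}.
\end{equation}


\section{The general case: replicas and linearization}

The CCP does not give \eqref{E:PI}, so under hypothesis (C) we need another
argument. It rests on the following inequality, which turns a question about
several ensembles into a question about two copies of one.

\begin{lemma}\label{T:replica}
Let $k\ge2$ and $j_1\ne j_2\ne\dotsb\ne j_k\ne j_1$. Let $A_i$ be a random matrix
with finite moments which is a function of $\X_{j_i}$, and let $A_i'$ be the
same function of an independent copy of $\X_{j_i}$. Then
\[
\abs{\E\tr(A_1\dotsm A_k)}\le\prod_{i=1}^k
\bigl\Vert\tr(A_iA_i'^*)\bigr\Vert_{L^k}^{1/2}.
\]
\end{lemma}

\begin{proof}
For each $j$ which occurs, let $T_j=\E\bigotimes_{i:\,j_i=j}A_i$. By H\"older's
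inequality,
\[
\norm{T_j}_2^2=\E\prod_{i:\,j_i=j}\tr(A_iA_i'^*)
\le\prod_{i:\,j_i=j}\bigl\Vert\tr(A_iA_i'^*)\bigr\Vert_{L^k}.
\]
By independence, $\E\tr(A_1\dotsm A_k)$ is a complete contraction of the tensors
$T_j$, in which every index is shared by two \emph{different} tensors.
Contracting two tensors over all their shared indices preserves this property.
By the Cauchy--Schwarz inequality, it produces a tensor whose Euclidean norm is
at most the product of their norms. Repeating this bounds the complete
contraction by $\prod_j\norm{T_j}_2$.
\end{proof}

We combine the lemma with the theorem of Meckes and Szarek \cite[Theorem 1 and
the remarks following it]{MS}. It states that if $\mathbf Y$ is a tuple such that
$\sqrt n\,\mathbf Y$ has the CCP and $\norm{\E Y_a}\le K$, and $P$ is a
$*$-polynomial of degree $d\ge1$, then
\begin{equation}\label{E:MS}
\Prob\bigl[\abs{\tr P(\mathbf Y)-\E\tr P(\mathbf Y)}\ge t\bigr]
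\le C\exp\bigl[-c\min\{t^2,nt^{2/d}\}\bigr],
\end{equation}
with constants independent of $n$. The tuple may contain deterministic
matrices, and it may be a concatenation of independent tuples with the CCP. The
net argument in \cite{MS} also shows that $\E\norm{Y_a}^q\le C_q$ for all $q$.

\begin{proof}[Proof of Theorem~\ref{T:model}(a)]
Assume (C). Say that $A$ has \emph{type} $j$ if it is a fixed polynomial in
$\X_j$ and in deterministic matrices of bounded norm, and write $a$ for the
corresponding element of the free model. We show by induction on $k$ that
\[
\E\tr(A_1\dotsm A_k)-n\tau_n(a_1\dotsm a_k)=O(1)
\]
whenever each $A_i$ has some type $j_i$. For $k=1$ the difference is zero. Both
terms are tracial, so two cyclically adjacent factors of the same type can be
merged. Suppose that there are no such factors, and write
$A_i=\E A_i+(A_i-\E A_i)$. A factor $\E A_i$ is deterministic with bounded norm,
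and can be merged with its neighbor. We may therefore assume that all the $A_i$
are centered, in which case $\tau_n(a_1\dotsm a_k)=0$. Conditionally on $A_i'$,
the variable $\tr(A_iA_i'^*)$ is centered. By \eqref{E:MS}, with
$A_i'^*/\norm{A_i'}$ as a deterministic matrix, its $L^k$ norm is at most
$C\norm{A_i'}$. Since $\norm{A_i'}$ has bounded moments, Lemma~\ref{T:replica}
gives $\E\tr(A_1\dotsm A_k)=O(1)$.

Now assume (P) with $v_n\to0$. We use a Hermitian version of the cyclic block
matrix of \cite{MS}. It suffices to treat a monomial $P(\X)=Y_1\dotsm Y_d$, where
each $Y_l$ is one of the $X_{ja}$. For $\abs\zeta=1$ let
\[
H_\zeta=\sum_{l\in\mathbb Z/d\mathbb Z}
\bigl(\zeta e_{l,l+1}+\bar\zeta e_{l+1,l}\bigr)\otimes Y_l ,
\]
where the $e_{l,l'}$ are the matrix units of $M_d$. This is a sum of $m$
independent bounded Hermitian matrices satisfying $\mathrm{PI}(C_dv_n)$. The
algebras $M_d\otimes\mathcal A_j$ are free over $M_{dn}$, so the corresponding
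free sum $h_\zeta$ is the same expression in $\x$. The mean spectral measure of
$H_\zeta$ and the spectral measure of $h_\zeta$ are supported in a fixed compact
set. By Proposition~\ref{T:sum}(i), after rescaling, the difference of their
Stieltjes transforms tends to zero on an interval. By compactness and analytic
continuation, the difference of their $d$th moments tends to zero as well.
Multiply this difference by $\bar\zeta^d$ and average over the circle. The result
is $n^{-1}\E\tr P(\X)-\tau_n(P(\x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
Every polynomial $P$ is the sum of a constant and of alternating products
$Q_1\dotsm Q_k$, where $Q_i$ is a polynomial in the variables of the $j_i$th
tuple, $j_i\ne j_{i+1}$, and $\tau(Q_i(\s_{j_i}))=0$. By freeness, the constant is
$\tau(P(\s_1,\dotsc,\s_m))$. By hypothesis, $EQ_i(\x_{j_i})=\Delta_{j_i}(Q_i)$
tends to zero in $L^2(\tau_n)$. All $L^q$ norms of $Q_i(\x_{j_i})$ are bounded
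uniformly in $n$. So H\"older's inequality and freeness over $M_n$ show that
$\tau_n$ of each alternating product tends to zero. By
Theorem~\ref{T:model}(a), $n^{-1}\E\tr P(\X)$ has the required limit.

Almost sure convergence follows from the Borel--Cantelli lemma. Under (C) use
\eqref{E:MS}. Under (P) use \eqref{E:GM}, noting that $n^{-1}\tr P$ is
$Cn^{-1/2}$-Lipschitz on tuples with operator norms at most $K$.
\end{proof}

For norms we use Pisier's linearization \cite{Pisier}. By a \emph{pencil} we mean
an expression
\[
L(\mathbf u)=a_0\otimes1+\sum_i\bigl(a_i\otimes u_i+a_i^*\otimes u_i^*\bigr),
\]
with coefficients in some $M_k$ and with $a_0$ Hermitian.

\begin{lemma}\label{T:lin}
Let $\mathbf U^{(n)}$ and $\mathbf u^{(n)}$ be sequences of tuples of unitaries in
unital $C^*$-algebras, all of the same length. Suppose that
\begin{equation}\label{E:pencil}
\limsup\bigl(\lmax L(\mathbf U^{(n)})-\lmax L(\mathbf u^{(n)})\bigr)\le0
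\end{equation}
for every pencil $L$. Then
$\limsup\bigl(\Vert P(\mathbf U^{(n)})\Vert-\Vert P(\mathbf u^{(n)})\Vert\bigr)\le0$
for every $*$-polynomial $P$.
\end{lemma}

\begin{proof}
Let $\mathbf U$ and $\mathbf u$ be the classes of the two sequences in the
$C^*$-ultraproducts along any nonprincipal ultrafilter. The norm of
$a_0\otimes1+\sum a_i\otimes u_i$ is $\lmax$ of its Hermitian dilation, which is a
pencil. So \eqref{E:pencil} says that $1\mapsto1$, $u_i\mapsto U_i$ defines a
complete contraction. By \cite{Pisier}, a unital complete contraction on the
span of $1$ and a family of unitaries, which maps each of them to a unitary,
extends to a $*$-homomorphism on the $C^*$-algebra they generate. Hence
$\norm{P(\mathbf U)}\le\norm{P(\mathbf u)}$ for every choice of ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:model}(b) and~\ref{T:main}(b)]
After rescaling, we may assume that $K=1$. Put $U_{ja}=e^{iX_{ja}}$. Let
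$u_{ja}=e^{ix_{ja}}$ in the case of Theorem~\ref{T:model}, and let
$u_{ja}=e^{is_{ja}}$ in the case of Theorem~\ref{T:main}. In the latter case
$\norm{s_{ja}}\le1$, because the moments converge and $\tau$ is faithful. The
function $x$ is a uniform limit on $[-1,1]$ of polynomials in $e^{\pm ix}$. By
Lemma~\ref{T:lin}, the upper bounds on norms will therefore follow if
\eqref{E:pencil} holds almost surely for each pencil in a countable dense set.

Fix a pencil with coefficients in $M_k$. Absorbing $a_0$ into the first summand,
write $L(\mathbf U)=\sum_jY_j$ and $L(\mathbf u)=\sum_jy_j$, where $Y_j$ is a
Lipschitz function of $\X_j$. The $Y_j$ are independent, bounded, Hermitian
$kn\times kn$ matrices satisfying $\mathrm{PI}(C_Lv_n)$. After rescaling, they meet
the hypotheses of Proposition~\ref{T:sum}(ii) for large $n$. By \eqref{E:GM},
$\lmax(\sum Y_j)-\E\lmax(\sum Y_j)\to0$ almost surely. So it remains to prove that
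\begin{equation}\label{E:goal}
\limsup\Bigl(\E\lmax\Bigl(\sum Y_j\Bigr)-\lmax\Bigl(\sum y_j\Bigr)\Bigr)\le0 .
\end{equation}
In the case of Theorem~\ref{T:model}, $(y_j)$ is the free model of $(Y_j)$, and
\eqref{E:goal} is Proposition~\ref{T:sum}(ii).

In the case of Theorem~\ref{T:main}, the $y_j$ are free over $\cB=M_k$. Let
$\lambda=\lmax(\sum y_j)+2\gamma$ with $\gamma>0$ fixed. Applied in the von Neumann
algebra of the trace, Lemma~\ref{T:free}(i) provides $\omega_j,g\in M_k$ such that
\[
\omega_j\otimes1-y_j\ge2\gamma,\qquad
(\mathrm{id}\otimes\tau)(\omega_j\otimes1-y_j)^{-1}=g,\qquad
\sum_j\omega_j-(m-1)g^{-1}=\lambda .
\]
By hypothesis and \eqref{E:GM}, almost surely
$\limsup\norm{Q(\X_j)}\le\norm{Q(\s_j)}$ for all $Q$. Thus $\s_j\mapsto(\X_j)_n$
extends to a $*$-homomorphism into $\prod M_n/\bigoplus M_n$. Tensoring it with
$M_k$, we see that almost surely $\omega_j\otimes I-Y_j\ge\gamma$ for all large
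$n$. Define $Y_j'$ by
\[
\omega_j\otimes I-Y_j'=\phi(\omega_j\otimes I-Y_j),\qquad\phi(x)=\max\{x,\gamma\}.
\]
Then $Y_j'$ is bounded, satisfies $\mathrm{PI}(C_Lv_n)$, and equals $Y_j$ with
probability tending to one. Moreover, $(\omega_j\otimes I-Y_j')^{-1}$ is a
continuous function of $\omega_j\otimes I-Y_j$. It can therefore be approximated
uniformly by $k\times k$ matrices of polynomials in $\X_j$, and the same
polynomials in $\s_j$ approximate $(\omega_j\otimes1-y_j)^{-1}$. The hypothesis on
$\Delta_j$ now gives
\[
\bigl\Vert\E(\omega_j\otimes I-Y_j')^{-1}-g\otimes I\bigr\Vert\to0 .
\]
So for each $\eps>0$ and all large $n$, we may apply \eqref{E:explicit} to the
$Y_j'$, with the matrices $\omega_j\otimes I$ and $(1+\eps)g\otimes I$. We obtain
\[
\limsup\E\lmax\Bigl(\sum Y_j\Bigr)=\limsup\E\lmax\Bigl(\sum Y_j'\Bigr)
\le\lambda+\eps(m-1)\Vert g^{-1}\Vert .
\]
Letting $\eps\to0$ and then $\gamma\to0$ proves \eqref{E:goal}.

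Finally, the matching lower bound in Theorem~\ref{T:main}(b) follows from part
(a). Indeed, $\norm A^{2q}\ge n^{-1}\tr(A^*A)^q$ for every $A\in M_n$, and
$\tau((a^*a)^q)^{1/2q}\to\norm a$ as $q\to\infty$ because $\tau$ is faithful.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} G.~W. Anderson, Convergence of the largest singular value of a
polynomial in independent Wigner matrices, \emph{Ann. Probab.} 41 (2013),
2103--2181.

\bibitem{AF} G.~W. Anderson and B.~Farrell, Asymptotically liberating sequences of
random unitary matrices, \emph{Adv. Math.} 255 (2014), 381--413.

\bibitem{ACDGM} B.~Au, G.~C\'ebron, A.~Dahlqvist, F.~Gabriel and C.~Male, Freeness
over the diagonal for large random matrices, \emph{Ann. Probab.} 49 (2021),
157--179.

\bibitem{BBvH} A.~S. Bandeira, M.~T. Boedihardjo and R.~van Handel, Matrix
concentration inequalities and free probability, \emph{Invent. Math.} 234 (2023),
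419--487.

\bibitem{BBCF} S.~T. Belinschi, H.~Bercovici, M.~Capitaine and M.~F\'evrier,
Outliers in the spectrum of large deformed unitarily invariant models,
\emph{Ann. Probab.} 45 (2017), 3571--3625.

\bibitem{Biane} P.~Biane, Processes with free increments, \emph{Math. Z.} 227
(1998), 143--174.

\bibitem{BC} C.~Bordenave and B.~Collins, Eigenvalues of random lifts and
polynomials of random permutation matrices, \emph{Ann. of Math.} 190 (2019),
811--875.

\bibitem{BvH} T.~Brailovskaya and R.~van Handel, Universality and sharp matrix
concentration inequalities, \emph{Geom. Funct. Anal.} 34 (2024), 1734--1838.

\bibitem{CDM} M.~Capitaine and C.~Donati-Martin, Strong asymptotic freeness for
Wigner and Wishart matrices, \emph{Indiana Univ. Math. J.} 56 (2007), 767--803.

\bibitem{CGTV} C.-F. Chen, J.~Garza-Vargas, J.~A. Tropp and R.~van Handel, A new
approach to strong convergence, arXiv:2405.16026.

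\bibitem{CM} B.~Collins and C.~Male, The strong asymptotic freeness of Haar and
deterministic matrices, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014), 147--163.

\bibitem{Dykema} K.~Dykema, On certain free product factors via an extended matrix
model, \emph{J. Funct. Anal.} 112 (1993), 31--60.

\bibitem{GS} A.~Guionnet and D.~Shlyakhtenko, Free diffusions and matrix models with
strictly convex interaction, \emph{Geom. Funct. Anal.} 18 (2009), 1875--1916.

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen, A new application of random
matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, \emph{Ann. of
Math.} 162 (2005), 711--775.

\bibitem{Kargin} V.~Kargin, Subordination for the sum of two random matrices,
\emph{Ann. Probab.} 43 (2015), 2119--2150.

\bibitem{Klartag} B.~Klartag, Logarithmic bounds for isoperimetry and slices of
convex sets, \emph{Ars Inven. Anal.} (2023), Paper No.~4.

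\bibitem{Ledoux} M.~Ledoux, \emph{The Concentration of Measure Phenomenon}, American
Mathematical Society, 2001.

\bibitem{Lehner} F.~Lehner, Computing norms of free operators with matrix
coefficients, \emph{Amer. J. Math.} 121 (1999), 453--486.

\bibitem{Male} C.~Male, The norm of polynomials in large random and deterministic
matrices, \emph{Probab. Theory Related Fields} 154 (2012), 477--532.

\bibitem{EMeckes} E.~S. Meckes, \emph{The Random Matrix Theory of the Classical
Compact Groups}, Cambridge University Press, 2019.

\bibitem{MS} M.~W. Meckes and S.~J. Szarek, Concentration for noncommutative
polynomials in random matrices, \emph{Proc. Amer. Math. Soc.} 140 (2012),
1803--1813.

\bibitem{PV} L.~Pastur and V.~Vasilchuk, On the law of addition of random matrices,
\emph{Comm. Math. Phys.} 214 (2000), 249--286.

\bibitem{Pisier} G.~Pisier, A simple proof of a theorem of Kirchberg and related
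results on $C^*$-norms, \emph{J. Operator Theory} 35 (1996), 317--335.

\bibitem{Schultz} H.~Schultz, Non-commutative polynomials of independent Gaussian
random matrices. The real and symplectic cases, \emph{Probab. Theory Related
Fields} 131 (2005), 261--309.

\bibitem{Shl} D.~Shlyakhtenko, Random Gaussian band matrices and freeness with
amalgamation, \emph{Internat. Math. Res. Notices} (1996), no.~20, 1013--1025.

\bibitem{Voi91} D.~Voiculescu, Limit laws for random matrices and free products,
\emph{Invent. Math.} 104 (1991), 201--220.

\bibitem{Voi00} D.~Voiculescu, The coalgebra of the free difference quotient and
free probability, \emph{Internat. Math. Res. Notices} (2000), no.~2, 79--106.

\bibitem{VDN} D.~Voiculescu, K.~Dykema and A.~Nica, \emph{Free Random Variables},
American Mathematical Society, 1992.

\bibitem{Zimmermann} D.~Zimmermann, Logarithmic Sobolev inequalities for mollified
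compactly supported measures, \emph{J. Funct. Anal.} 265 (2013), 1064--1083.

\end{thebibliography}

\end{document}
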